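\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Or}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cS}{{\cal S}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newenvironment{remark}{\begin{rem}\normalfont}{\end{rem}}

\title{Statistics of TASEP\\ with slowly varying jump rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We consider the totally asymmetric simple exclusion process with jump rates that vary on the macroscopic scale, for instance rate $c(x/N)$ at site $x$. The characteristics of this model are curved and no exact solution is known. We prove that particles fluctuate on the scale $N^{1/3}$ and we identify the limit law. Each characteristic contributes the passage time of the directed landscape in a quadratic potential, whose strength is proportional to $c''$. When several characteristics merge, the limit distribution is the product of their contributions. The factors are in general not Tracy-Widom distributions. In particular, the Tracy-Widom law fails for the current through a smooth bottleneck.
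\end{abstract}

\section{Introduction and main result}
In the totally asymmetric simple exclusion process (TASEP), particles occupy distinct sites of $\Z$. Each one moves a step to the right after an exponential waiting time, provided that the target site is free. We write $x_n(T)$ for the position of particle $n$ at time $T$, with labels increasing from right to left. TASEP is a standard model of single-lane traffic and a basic member of the Kardar-Parisi-Zhang (KPZ) universality class.

When all rates equal one, the characteristics of the hydrodynamic equation are straight lines and the fluctuations are well understood. They have order $T^{1/3}$ and follow the GUE Tracy-Widom law for step initial data~\cite{Jo00}, and the GOE Tracy-Widom law for flat initial data~\cite{FO18}. General initial data lead to variational formulas~\cite{CLW16}, to the KPZ fixed point~\cite{MQR21} and to the directed landscape~\cite{DOV22,DV21}. The last two limits are now known for partial asymmetry as well~\cite{ACH24a,ACH24b}. Ferrari and Nejjar showed that the law at a shock is a product of two Tracy-Widom distributions~\cite{FN15}, and that it has three factors where two shocks merge~\cite{FN20}. The picture behind their results is that every characteristic through the observation point supplies an independent Tracy-Widom variable.

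It is natural to ask how much of this picture survives when the medium is not homogeneous, that is, when the rate at site $x$ is $c(x/N)$ for a smooth function $c$. The hydrodynamic limit of this model is known~\cite{CR97,RT08,GKS10}. The determinantal structure, however, is not available, and to our knowledge no limit law for the fluctuations has been obtained for general $c$. Other particle systems have been designed to remain solvable in inhomogeneous space~\cite{BPe18,KPS19}, and TASEP itself remains solvable for particle- and hole-dependent rates~\cite{EK07,BP08}. In the regular regime of these models one finds the Tracy-Widom law again, which suggests that it is the general answer.

We show that it is not. The exponent $1/3$ and the independence of distinct characteristics persist. But the law attached to a characteristic depends on the curvature of the medium along the whole curve. It is the passage time of the directed landscape in a time-dependent quadratic potential, and the solvable cases of TASEP are those in which this potential vanishes. Quadratic potentials appeared, on a physical level of rigour, in the work of Barraquand, Le Doussal and Rosso on the KPZ equation with time-dependent noise~\cite{BLR20}.

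The main difficulty is that the rates change by $N^{-1/3}$ across the correlation length $N^{2/3}$. Summed along a path this gives $N^{2/3}$, much more than the fluctuations, so a comparison with the homogeneous model is useless. Our starting point is that the equations of a characteristic define a solvable model which agrees with the given one \emph{to first order} along that curve. The remainder acts exactly on the scale $N^{1/3}$ and becomes the potential.

For the solvable model we need convergence to the Airy sheet. We prove it along the lines of~\cite{CH14,DNV23,DV21} and claim no novelty for that part of the method. The device of prolonging a path at both ends in Proposition~\ref{propUniform} comes from~\cite{BSS14}.

\subsubsection*{The main result}
Fix a smooth bounded function $\lambda:\R^2\to(0,\infty)$ and let $N\gg1$. Particle $n$ jumps from $x-1$ to $x$ at rate $\lambda((x+n)/N,n/N)$. Site-dependent rates correspond to $\lambda(x,y)=c(x-y)$.

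The labels run either over $\Z$ or over $n\geq1$, and the non-random initial condition satisfies
\begin{equation}\label{eqIC}
x_n(0)+n=Nf(n/N)+\Or(1).
\end{equation}
Here $f$ is continuous, piecewise smooth and non-increasing, on $\R$ or on $[0,\infty)$ respectively. In the first case we assume $f(-\infty)=\infty$. The step initial condition is $f\equiv0$ on $[0,\infty)$. We call $\{(f(v),v)\}$ the initial curve.

To leading order, particle $Ny$ reaches site $N(x-y)$ at time $N\cT$, where
\begin{equation}\label{eqVar}
\cT=\sup_\Gamma{\cal I}(\Gamma),\qquad {\cal I}(\Gamma)=\int\frac{\big(\sqrt{X'}+\sqrt{Y'}\big)^2}{\lambda(X,Y)}\,dr .
\end{equation}
The supremum is over curves $\Gamma=(X,Y)$ with non-decreasing coordinates from the initial curve to $(x,y)$. The Euler-Lagrange equations can be written as
\begin{equation}\label{eqChar}
X'=A^2,\quad Y'=B^2,\quad A'=A^2\lambda_x,\quad B'=B^2\lambda_y,\quad A+B=\lambda(X,Y).
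\end{equation}
A \emph{characteristic} is a solution on an interval $0\leq r\leq r_*$, with $A,B>0$, which leaves a point $(f(v),v)$ in one of two ways:
\begin{itemize}
\item \emph{smooth start:} $f$ is smooth near $v$ and $f'(v)=-A(0)/B(0)$;
\item \emph{corner start:} $f'(v-)<-A(0)/B(0)<f'(v+)$, where $f'(0-)=-\infty$ if the labels are $n\geq1$.
\end{itemize}
To a characteristic we attach an intrinsic time $t$, a duration $\tau$ and a potential $V$,
\begin{equation}\label{eqV}
t(r)=\int_0^r\Big(\frac1A+\frac1B\Big),\qquad \tau=t(r_*),\qquad V(t(r))=\frac{2A^3B^3\lambda_{xy}}{\lambda}.
\end{equation}
We also set $\kappa=\infty$ for a corner start and, for a smooth start,
\begin{equation}\label{eqKappa}
\kappa=\frac{2AB^2}{\lambda^2}\big(B^2f''(v)-A(\lambda_x+\lambda_y)\big)\Big|_{r=0}.
\end{equation}

Below, $\gamma$ always denotes a continuous function on $[0,\tau]$ with $\gamma(\tau)=0$. If $\kappa=\infty$, we require in addition $\gamma(0)=0$ and we omit all terms containing $\kappa$. The characteristic is \emph{non-degenerate} if
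\begin{equation}\label{eqQ}
Q(\gamma)=\int_0^\tau(\gamma'^2-V\gamma^2)\,dt+\kappa\gamma(0)^2>0\quad\textrm{for all }\gamma\in H^1,\ \gamma\neq0.
\end{equation}
This is the classical condition on the second variation of \eqref{eqVar}. It excludes caustics, and it is automatic when $V\leq0$ and $\kappa\geq0$.

Let $\cL(x,s;y,t)$ be the directed landscape~\cite{DOV22}. The length $|\gamma|_\cL$ of a path is the infimum of $\sum_k\cL(\gamma(s_k),s_k;\gamma(s_{k+1}),s_{k+1})$ over all partitions of $[0,\tau]$. Define
\begin{equation}\label{eqChi}
\chi=\sup_\gamma H(\gamma),\qquad H(\gamma)=|\gamma|_\cL+\int_0^\tau V(t)\gamma(t)^2dt-\kappa\gamma(0)^2,
\end{equation}
and let $F_{\tau,V,\kappa}$ be the distribution function of $\chi$.

\begin{thm}\label{ThmMain}
Assume that the supremum \eqref{eqVar} is attained by exactly $\ell$ curves, and that each of them is a non-degenerate characteristic. Let $(\tau_k,V_k,\kappa_k)$ be their data and $A^{(k)},B^{(k)}$ the final values of $A,B$. Then the corresponding variables \eqref{eqChi} are almost surely finite. Moreover, for
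\begin{equation}
m=\lfloor Nx+\alpha N^{1/3}\rfloor,\quad n=\lfloor Ny+\beta N^{1/3}\rfloor,\quad T=N\cT+sN^{1/3},
\end{equation}
we have
\begin{equation}\label{eqMain}
\lim_{N\to\infty}\Pb(x_n(T)\geq m-n)=\prod_{k=1}^\ell F_{\tau_k,V_k,\kappa_k}\Big(s-\frac{\alpha}{A^{(k)}}-\frac{\beta}{B^{(k)}}\Big)
\end{equation}
at every point $s$ where the right-hand side is continuous.
\end{thm}

The case $\ell=1$ describes a point away from shocks, $\ell=2$ a shock, and $\ell\geq3$ a collision of shocks. For site-dependent rates the data have a simple meaning. The local density is $\rho=B/c$, the characteristic moves with speed $c(1-2\rho)$, and the current $J=c\rho(1-\rho)$ is constant along it. If $\vartheta$ is the macroscopic time and $\rho_0$ the initial density profile, then
\begin{equation}
dt=\frac{d\vartheta}{Jc},\qquad V=-2J^3c^2c'',\qquad \kappa=-2Jc^2\rho_0'\quad\textrm{(smooth start)}.
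\end{equation}

Without potential one has~\cite{DOV22,Jo03}
\begin{equation}\label{eqTW}
F_{\tau,0,\infty}(s)=F_{\rm GUE}(\tau^{-1/3}s),\qquad F_{\tau,0,0}(s)=F_{\rm GOE}(2^{2/3}\tau^{-1/3}s).
\end{equation}
So for $c\equiv1$ and piecewise linear $f$ we recover the product of three GOE distributions of~\cite{FN20}. Our second result says that the potential changes the shape of the law, and not only its centering and scale.

\begin{thm}\label{ThmNotTW}
Let $\kappa\in\{0,\infty\}$. Let $V$ be continuous, of constant sign, not identically zero, and such that \eqref{eqQ} holds. Then there are no $\sigma>0$ and $\mu\in\R$ such that $F_{\tau,V,\kappa}(\sigma s+\mu)=F_{\tau,0,\kappa}(s)$ for all $s$.
\end{thm}

\begin{cor}\label{CorBottleneck}
Let the rate at site $x$ be $c(x/N)$, where $c\geq c(0)=1$ and $c''(0)>0$. For the step initial condition, let $T_N$ be the time at which particle $N$ reaches the origin. Then
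\begin{equation}
\frac{T_N-4N}{(16N)^{1/3}}\ \Longrightarrow\ \sup_{\gamma(0)=\gamma(1)=0}\Big\{|\gamma|_\cL-8c''(0)\int_0^1\gamma(t)^2dt\Big\}.
\end{equation}
No centering and scaling turns the limit into a GUE Tracy-Widom variable.
\end{cor}
\begin{proof}
Take $(x,y)=(1,1)$. Since $c\geq1$ and $(\sqrt{X'}+\sqrt{Y'})^2\leq2(X'+Y')$, the diagonal is the only maximizer and $\cT=4$. Along it $A=B=1/2$, $\tau=16$, $V=-c''(0)/32$ and $\kappa=\infty$. Apply the two theorems and rescale the landscape to unit time, which multiplies $V$ by $\tau^2$.
\end{proof}

We do not have explicit formulas for $F_{\tau,V,\kappa}$, and we do not treat caustics or partial asymmetry.

\paragraph{Outline.} Section~\ref{SectAdditive} introduces the solvable model attached to a characteristic and gives its scaling limit and a uniform upper bound. Theorem~\ref{ThmMain} is proved in Section~\ref{SectProof} and Theorem~\ref{ThmNotTW} in Section~\ref{SectNotTW}. The asymptotic analysis is in Appendix~\ref{AppLines}.

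\section{TASEP with additive rates}\label{SectAdditive}
Let $\omega(i,j)$ be the waiting time of particle $j$ for its jump to site $i-j$, counted from the moment this jump becomes possible. Thus $\omega(p)=E_p/\lambda(p/N)$, where the $E_p$, $p\in\Z^2$, are independent standard exponential variables. An up-right lattice path from an initial point $(x_j(0)+j+1,j)$ to $P=(m,n)$ is called \emph{admissible}. Let $G$ be the largest total weight of an admissible path. The usual recursion for the jump times gives
\begin{equation}\label{eqLPP}
\Pb(x_n(T)\geq m-n)=\Pb(G\leq T).
\end{equation}

\subsubsection*{Coordinates along a characteristic}
Fix one characteristic and prolong it slightly at both ends as a solution of \eqref{eqChar}. For $p=(i,j)$ define $r_1,r_2$ by $X(r_1)=i/N$ and $Y(r_2)=j/N$. Set $A_i=A(r_1)$, $B_j=B(r_2)$ and
\begin{equation}
u(p)=\tfrac12N^{1/3}(r_1-r_2),\quad t(p)=t(r_2),\quad \Psi(p)=N\int_0^{r_1}A\,dr+N\int_0^{r_2}B\,dr.
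\end{equation}
So $u$ is the transversal coordinate in units of $N^{2/3}$, and $t$ labels the rows. We write $u,t,u',t'$ for the coordinates of points $p,p'$. The cylinder $\cC_\e$ is the set of lattice points within distance $\e N$ of the dilated characteristic $N\Gamma$. In it, $|u|\leq C\e N^{1/3}$.

The comparison model has the weights
\begin{equation}
\omega^0(p)=E_p/(A_i+B_j).
\end{equation}
For $p\leq p'$, let $G^0(p,p')$ be its last passage time from $p$ to $p'$, with both ends included, and let
\begin{equation}
\bar G(p,p')=N^{-1/3}\big(G^0(p,p')-\Psi(p')+\Psi(p)\big).
\end{equation}
Moving a point by $\Or(1)$ changes $u$, $t$ and $N^{-1/3}\Psi$ by $o(1)$. We do not comment on such roundings again.

\begin{lem}\label{lemExpansion}
For small $\e$ and $p\in\cC_\e$,
\begin{equation}\label{eqRatio}
\frac{\omega(p)}{\omega^0(p)}=1+N^{-2/3}u^2\Big(\frac{V(t)}{(AB)(t)}+\Or(N^{-1/3}|u|)\Big).
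\end{equation}
If $p\in\cC_\e$ is an initial point, then $t=\Or(\e)$, and $b(p)=N^{-1/3}\Psi(p)$ satisfies
\begin{equation}\label{eqBoundary}
\begin{aligned}
b(p)&=\kappa u^2+\Or(N^{-1/3}(1+|u|^3))&&\textrm{for a smooth start},\\
b(p)&\geq C^{-1}N^{1/3}|u|-CN^{-1/3}&&\textrm{for a corner start}.
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
Let $R(r_1,r_2)=\lambda(X(r_1),Y(r_2))-A(r_1)-B(r_2)$. Equations \eqref{eqChar} say exactly that $R$ and its gradient vanish for $r_1=r_2$. Hence $\partial_1^2R=-\partial_1\partial_2R=-A^2B^2\lambda_{xy}$ there, and
\begin{equation}
R=-\tfrac12A^2B^2\lambda_{xy}(r_1-r_2)^2+\Or(|r_1-r_2|^3).
\end{equation}
Since $\omega/\omega^0=1-R/\lambda$, this is \eqref{eqRatio}.

Let $\psi(w)$ be the value of $\Psi/N$ at the point $N(f(w),w)$. Then $\psi(v)=0$ and $\psi'=f'/A(r_1)+1/B(r_2)$. For a corner start this gives $\psi(w)\geq C^{-1}|w-v|$ near $v$. For a smooth start it gives
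\begin{equation}
\psi'(v)=0,\qquad \psi''(v)=\frac{f''}{A}-\frac{\lambda_x+\lambda_y}{B^2},\qquad \frac{d(r_1-r_2)}{dw}(v)=-\frac{\lambda}{AB^2}.
\end{equation}
Both statements in \eqref{eqBoundary} follow.
\end{proof}

\subsubsection*{Convergence to the Airy sheet}
Consider for the moment any array of independent exponential weights with rates $A_i+B_j$, where $i\geq1$, $1\leq j\leq n$ and $A_i,B_j\in[C_0^{-1},C_0]$. With sums over $i\leq m$ and $j\leq n$, put
\begin{equation}\label{eqSums}
\mu_m=\sum\frac1{A_i}+\sum\frac1{B_j},\quad \Phi_m=\sum\frac1{A_i^2}-\sum\frac1{B_j^2},\quad \Theta_m=\sum\frac1{A_i^3}+\sum\frac1{B_j^3}.
\end{equation}
Let $m_0$ minimize $|\Phi_m|$, and set $\sigma=\Theta_{m_0}^{1/3}$ and $y_m=\Phi_m/(2\sigma^2)$. Define $\Lambda_k(m)$ by requiring that $\Lambda_1(m)+\cdots+\Lambda_k(m)$ be the largest weight of $k$ disjoint up-right paths in $[1,m]\times[1,n]$. Finally let $\cA^n_k(y_m)=(\Lambda_k(m)-\mu_m)/\sigma$, interpolated linearly.

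\begin{prop}\label{propLines}
As $n\to\infty$, for any choice of the parameters, $(\cA^n_k)_{k\geq1}$ converges in law, uniformly on compact sets, to the parabolic Airy line ensemble $(\cA_k)_{k\geq1}$. Moreover $\Pb(\cA^n_1(y_{m_0})\geq s)\leq Ce^{-s}$ for $s\geq0$ and $n\geq C$, where $C$ depends only on $C_0$.
\end{prop}

The proof is in Appendix~\ref{AppLines}. For the rectangle with corners $p\leq p'$ in our comparison model, the three sums \eqref{eqSums} are Riemann sums:
\begin{equation}\label{eqRiemann}
\begin{gathered}
\mu=\Psi(p')-\Psi(p)+\Or(1),\qquad \Phi=2N^{2/3}(u'-u)+\Or(1),\\
\Theta=N(t'-t)+\Or\big(1+N^{2/3}(|u|+|u'|)\big).
\end{gathered}
\end{equation}

\begin{cor}\label{corOnePoint}
Let $t'-t\geq\eta/8$ and $|u|,|u'|\leq C\e N^{1/3}$, with $\e/\eta$ small. Then
\begin{equation}
\bar G(p,p')=-(1+\Or(\e/\eta))\frac{(u'-u)^2}{t'-t}+(t'-t)^{1/3}\xi,
\end{equation}
where the first term is deterministic. For $N\geq N_0(\eta)$ we have $\Pb(\xi\geq s)\leq Ce^{-s/2}$. For each $a>0$ there is $C_a$ such that $\Pb(\xi\leq-C_a)\leq a$ for $N\geq N_0(\eta,a)$. The constants $C,C_a$ do not depend on $p,p',\eta,\e$.
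\end{cor}
\begin{proof}
Replacing $(A_i,B_j)$ by $(A_i+z,B_j-z)$ leaves the weights unchanged and turns $\mu$ into the convex function $\mu(z)=\mu-z\Phi+z^2\Theta(1+\Or(z))$. Its minimum is at some $z=\Or(\e/\eta)$ and equals $\mu-(1+\Or(\e/\eta))\Phi^2/(4\Theta)$. For this $z$ the new value of $\Phi$ is zero. Now use \eqref{eqRiemann} and Proposition~\ref{propLines} at $m=m_0$. The convergence is uniform because it holds along arbitrary sequences of parameters.
\end{proof}

We recall from~\cite[Definition~8.1]{DOV22} that the Airy sheet $\cS=\cL(\cdot,0;\cdot,1)$ is continuous, is invariant in law under diagonal shifts, and can be coupled with $\cA$ as follows. Write $\cA[(z,k)\to y]$ for the last passage value across $\cA$ from position $z$ on line $k$ to position $y$ on line $1$. Then $\cS(0,\cdot)=\cA_1$, and almost surely, for all rational $x>0,y,y'$ and all large $k$,
\begin{equation}\label{eqSheet}
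\cS(x,y)-\cS(x,y')=\cA[(z_k,k)\to y]-\cA[(z_k,k)\to y'],\qquad z_k=-\sqrt{k/(2x)}.
\end{equation}

\begin{prop}\label{propSheet}
Let $p$ and $p'$ vary along two rows whose times converge to $t<t'$. As a function of $(u,u')$, $\bar G(p,p')$ converges in law to $\cL(u,t;u',t')$, uniformly on compact sets.
\end{prop}
\begin{proof}
Fix $u_0$ and let $d=t'-t$. Set $S^N(x,y)=d^{-1/3}\bar G(p,p')$ for $u=u_0+d^{2/3}x$ and $u'=u_0+d^{2/3}y$. Since $u_0$ is arbitrary, it is enough to prove $S^N\to\cS$ on $\{x\geq0\}$.

By Proposition~\ref{propLines} and \eqref{eqRiemann}, $S^N(x,\cdot)$ converges in law to $\cA_1(\cdot-x)$ for each $x$. Rotating the array by a half turn gives the same for $S^N(\cdot,y)$. By crossing of paths, $S^N(x,y')-S^N(x,y)$ is non-decreasing in $x$ for $y<y'$. On a square, the increments in either variable are therefore bounded by those along the sides, and $S^N$ is tight.

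Build the lines $\Lambda_k$ from the array that starts at the column $x=0$. Let $(S,\cA)$ be a subsequential limit of $S^N$ and these lines, and couple $\cS$ to $\cA$ as in \eqref{eqSheet}. We show that $S=\cS$.

Give the vertex $(m,k)$ the weight $\Lambda_k(m)-\Lambda_k(m-1)$. Let $\hat G$ denote passage times for these weights, along paths which increase $m$ or decrease $k$. The RSK isometry~\cite{NY04,DNV22} states that the passage time from $(i,1)$ to $(m,n)$ in the original array equals $\hat G((i,n),(m,1))$. For a vertex $q=(z,k)$ with $z\geq i$, put
\begin{equation}
D(m)=\hat G((i,n),(m,1))-\hat G(q,(m,1)).
\end{equation}
We claim that
\begin{equation}\label{eqQuasi}
D(m_2)\leq\max\{D(m_1),D(m_3)\}\quad\textrm{for }z\leq m_1<m_2<m_3.
\end{equation}
Indeed, consider the optimal path from $(i,n)$ to $(m_2,1)$. If $q$ lies weakly below it, then it meets the optimal path from $q$ to $(m_1,1)$, and exchanging their tails gives $D(m_2)\leq D(m_1)$. Otherwise it meets the optimal path from $q$ to $(m_3,1)$, and $D(m_2)\leq D(m_3)$.

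Property \eqref{eqQuasi} passes to the limit, so it holds for $y\mapsto S(x,y)-\cA[(z,k)\to y]$. By \eqref{eqSheet} it then holds for $y\mapsto S(x,y)-\cS(x',y)$, for all rational $x,x'>0$. This function equals $2(x-x')y$ plus a term which is tight in $y$. If $x'>x$, it is unbounded from below as $y\to+\infty$, and \eqref{eqQuasi} forces it to be non-increasing. If $x'<x$, it is non-decreasing by the same argument at $-\infty$. Letting $x'\to x$ shows that $S(x,\cdot)-\cS(x,\cdot)$ is constant.

After adding $(x-y)^2$, both terms are stationary Airy$_2$ processes. Their spatial averages converge to the same number by ergodicity~\cite{PS02}. Hence the constant is zero.
\end{proof}

\subsubsection*{A uniform bound}
The maximizer of the true model is not a geodesic of the comparison model. We therefore need a bound which applies to all paths at once, up to macroscopic distances from the characteristic.

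\begin{prop}\label{propUniform}
Fix $\theta\in(0,1/4]$. There is $C$ such that for every small $\eta>0$ there is $\e_0(\eta)>0$ with the following property. For $N$ large there is an event $\Omega_\eta$, of probability at least $1-C\eta$, on which
\begin{equation}\label{eqUniform}
\bar G(p,p')\leq-(1-\theta)\frac{(u'-u)^2}{t'-t+\eta}+C(t'-t+\eta)^{1/3}\log(\eta^{-1}+|u|+|u'|)
\end{equation}
for all $p\leq p'$ in $\cC_{\e_0(\eta)}$.
\end{prop}
\begin{proof}
Tile the $(u,t)$-plane with boxes of size $\eta^{2/3}\times\eta/8$. Take two boxes $\Delta,\Delta'$ which meet the cylinder, with $\Delta'$ not earlier than $\Delta$. Let $o$ have the same $u$-coordinate as the center of $\Delta$ and be $\eta/4$ earlier. Let $o'$ be similarly $\eta/4$ later than the center of $\Delta'$. Write $e_1=(1,0)$. By Corollary~\ref{corOnePoint}, for each $p\in\Delta$ we have $\bar G(o,p-e_1)\geq-C\eta^{1/3}$ with probability at least $1/2$. The same holds for $\bar G(p'+e_1,o')$ with $p'\in\Delta'$.

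Order the vertices by row, and within a row by column. Fix a level $h$. If $\bar G(p,p')\geq h$ for some $p\in\Delta$ and $p'\in\Delta'$, select the largest such $p$. The event that a given $p$ is selected depends only on the weights of $p$ and of later vertices, so it is independent of $\bar G(o,p-e_1)$. Hence
\begin{equation}
\Pb\Big(\max_{\Delta\times\Delta'}\bar G\geq h\Big)\leq2\,\Pb\Big(\max_{p'\in\Delta'}\bar G(o,p')\geq h-C\eta^{1/3}\Big)\leq4\,\Pb\big(\bar G(o,o')\geq h-2C\eta^{1/3}\big).
\end{equation}
In the second step we selected the smallest $p'$.

For $p\in\Delta$ and $p'\in\Delta'$ we have $\eta/2\leq t(o')-t(o)\leq t'-t+\eta$, and
\begin{equation}
(u(o')-u(o))^2\geq(1-\theta/2)(u'-u)^2-C\eta^{4/3}.
\end{equation}
Take $\e_0/\eta$ small and the constant in \eqref{eqUniform} large. By the upper tail in Corollary~\ref{corOnePoint}, the probability that \eqref{eqUniform} fails on $\Delta\times\Delta'$ is then at most $C(\eta^{-1}+|u(o)|+|u(o')|)^{-20}$. The sum over all pairs of boxes is at most $C\eta$.
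\end{proof}

\section{Proof of Theorem~\ref{ThmMain}}\label{SectProof}
The proof has three parts.
\begin{enumerate}
\item The maximizer lies in a thin cylinder around one of the $\ell$ characteristics. Inside it, the true weight of a path equals its weight in the comparison model plus a quadratic term (Steps I and II).
\item Non-degeneracy confines all competitive paths to distance $\Or(N^{2/3})$ from the characteristic, and they are equicontinuous on this scale (Step III).
\item Cutting the cylinder into finitely many slabs and using Proposition~\ref{propSheet} identifies the limit. The first and last slabs can be discarded, which gives independence (Steps IV to VI).
\end{enumerate}

\paragraph{I. Reduction to cylinders.}
\begin{lem}\label{lemMacro}
For every $\e>0$ there is $c_0>0$ such that, with probability tending to one, every admissible path not contained in one of the $\ell$ cylinders $\cC_\e$ has weight at most $N(\cT-c_0)$.
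\end{lem}
\begin{proof}
Parametrized by $X+Y$, the relevant monotone curves form a compact family of Lipschitz curves. The functional ${\cal I}$ is upper semicontinuous on it, since its integrand is concave in the velocity. So there is $c_0>0$ such that ${\cal I}(\Gamma)\leq\cT-2c_0$ for every $\Gamma$ which starts within $c_0$ of the initial curve, ends within $c_0$ of $(x,y)$, and is not contained in the $\e/2$-neighborhood of a maximizer.

Cut an admissible path into pieces of $aN$ steps, and let $N\Gamma$ be the polygon through the cut points. On each piece, $\lambda$ is constant up to a factor $1+\Or(a)$. Enlarge the rectangle spanned by a piece to one with corners on a grid of mesh $a^2N$. The number of such rectangles is bounded in $N$, so the law of large numbers for constant rates~\cite{Ro81} applies to all of them simultaneously. It bounds the weight of the path by $N({\cal I}(\Gamma)+\Or(\sqrt a))$. Now take $a$ small.
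\end{proof}

\paragraph{II. The quadratic potential.}
Until Step VI we fix one characteristic. For an admissible path $\pi$ with first vertex $p_0$, set
\begin{equation}
W=N^{-1/3}\Big(\sum_{p\in\pi}\omega(p)-\Psi(P)\Big),\qquad W^0=N^{-1/3}\Big(\sum_{p\in\pi}\omega^0(p)-\Psi(P)\Big),
\end{equation}
and $\bar W=W^0+b(p_0)$. If $\pi$ is cut into a bounded number of segments, then $\bar W$ is at most the sum of $\bar G$ over the segments, up to $o(1)$.

Let $\delta=\tau/M$ and $t_k=k\delta$. For $0\leq k<M$, slab $k$ consists of the rows with $t_k\leq t<t_{k+1}$. The first slab is extended downwards and the last one upwards. Let $u_k$ be the $u$-coordinate of the first vertex of $\pi$ in slab $k$. Put $u_M=0$, which equals $u(P)$ up to $\Or(N^{-1/3})$. Finally set
\begin{equation}
\|\pi\|=\max_{p\in\pi}|u(p)|,\qquad \osc(\pi)=\max_k\ \max_{p\in\pi\cap\,\textrm{slab }k}|u(p)-u_k|.
\end{equation}

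\begin{lem}\label{lemPotential}
Let $\e\leq\min\{\delta^3,\e_0(\eta)\}$ and let $N$ be large. On $\Omega_\eta$, every admissible path in $\cC_\e$ with $\max\{W,W^0\}\geq-N^{1/3}$ satisfies
\begin{equation}\label{eqPotential}
\Big|W-W^0-\delta\sum_{k<M}V(t_k)u_k^2\Big|\leq C\big(\delta\|\pi\|^2+\|\pi\|\osc(\pi)\big),
\end{equation}
with $C$ independent of $\delta,\eta,\e$. In particular $|W-W^0|\leq C\|\pi\|^2$.
\end{lem}
\begin{proof}
Let $Nw_k$ be the $\omega^0$-weight of $\pi$ in slab $k$. Along the characteristic $d\Psi=NAB\,dt$, so \eqref{eqUniform} gives $w_k\leq\int_{t_k}^{t_{k+1}}AB\,dt+C\e$. The hypothesis and \eqref{eqRatio} give $\sum_kw_k\geq\int_0^\tau AB\,dt-C\e$. Together these imply
\begin{equation}
|w_k-\delta\,(AB)(t_k)|\leq C\e/\delta+C\delta^2\leq C\delta^2.
\end{equation}
By \eqref{eqRatio}, for $p\in\pi$ in slab $k$,
\begin{equation}
N^{2/3}\Big(\frac{\omega(p)}{\omega^0(p)}-1\Big)=\frac{V(t_k)u_k^2}{(AB)(t_k)}+\Or\big(\delta\|\pi\|^2+\|\pi\|\osc(\pi)\big).
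\end{equation}
Multiply by $\omega^0(p)/N$ and sum over $p\in\pi$.
\end{proof}

\paragraph{III. Localization.}
\begin{prop}\label{propLocalization}
For all $R,a>0$ there are $K,\e_1>0$ such that, for $N$ large, the following holds with probability at least $1-a$. Every admissible path in $\cC_{\e_1}$ with $W\geq-R$ satisfies $\|\pi\|\leq K$ and $W\leq K$. For a corner start it also satisfies $|u_0|\leq N^{-1/4}$.
\end{prop}
\begin{proof}
The embedding of $H^1$ into the continuous functions is compact. So \eqref{eqQ} implies that there are $\theta\in(0,1/4]$ and a finite $\kappa'$, equal to $\kappa$ for a smooth start, such that
\begin{equation}\label{eqCoercive}
\int_0^\tau(g'^2-Vg^2)\,dt+\kappa'g(0)^2\geq4\theta\int_0^\tau g'^2dt\quad\textrm{whenever }g(\tau)=0.
\end{equation}
From now on we use Proposition~\ref{propUniform} with this $\theta$. For small $\e$, \eqref{eqBoundary} gives $b(p_0)\geq\kappa'u_0^2-C\e\|\pi\|^2-o(1)$ for both kinds of start.

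Let $\delta$ be a small constant, to be fixed below. Choose $\eta\leq\theta\delta/2$ such that $\Pb(\Omega_\eta)\geq1-a$, and then $\e_1$ small in terms of $\delta$ and $\eta$. We work on $\Omega_\eta$. The constant $C'$ may depend on $\delta$ and $\eta$, while $C$ does not.

Put ${\cal E}=\sum_{k<M}(u_{k+1}-u_k)^2/\delta$. Applying \eqref{eqUniform} in each slab gives
\begin{equation}\label{eqB1}
\bar W\leq-(1-2\theta){\cal E}+C'\log(2+\|\pi\|).
\end{equation}
Cutting $\pi$ instead at the two vertices which realize $\osc(\pi)$ gives
\begin{equation}\label{eqB2}
\bar W\leq-\frac{\osc(\pi)^2}{4\delta}+C'\log(2+\|\pi\|).
\end{equation}
Average \eqref{eqB1} and \eqref{eqB2} with weights $1-\theta$ and $\theta$, and insert the result into $W=\bar W-b(p_0)+(W-W^0)$. Let $g$ be the linear interpolation of the points $(t_k,u_k)$. The sum in \eqref{eqPotential} may be replaced by $\int Vg^2$, with an error of the same order as the right-hand side there. Then \eqref{eqCoercive} yields
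\begin{equation}
W\leq-\theta{\cal E}-\frac{\theta\osc(\pi)^2}{4\delta}+C\big(\delta\|\pi\|^2+\|\pi\|\osc(\pi)\big)+C'\log(2+\|\pi\|).
\end{equation}

Let ${\cal E}^*={\cal E}+\osc(\pi)^2/\delta$. Since $\|\pi\|\leq\sqrt{\tau{\cal E}}+\osc(\pi)$, we have $\|\pi\|^2\leq C{\cal E}^*$, and the third term above is at most $C\sqrt\delta\,{\cal E}^*$. Fix $\delta$ so that $C\sqrt\delta\leq\theta/8$. We obtain
\begin{equation}
W\leq-C^{-1}\|\pi\|^2+C'\log(2+\|\pi\|),
\end{equation}
which proves the first two claims. It follows that $b(p_0)=\bar W-W^0$ is bounded from above, and the last claim follows from \eqref{eqBoundary}.
\end{proof}

In the remaining steps $\delta$ is a free parameter, which tends to $0$ after $N\to\infty$. We take $\eta=\delta$ and $\e\leq\min\{\delta^3,\e_0(\delta)\}$.

\begin{lem}\label{lemOsc}
Fix $K$ and $R$. For $\delta$ small and $N$ large, the following holds on $\Omega_\delta$. Every admissible path which starts in $\cC_\e$ and has $\max_k|u_k|\leq K$ and $\bar W\geq-R$ satisfies $\osc(\pi)\leq\delta^{1/3}$. In particular it stays in $\cC_\e$.
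\end{lem}
\begin{proof}
Otherwise, in some slab $k$ there is a first vertex $p$ with $|u(p)-u_k|>\delta^{1/3}$. Cut $\pi$ at the entrance of this slab and at $p$. All ends of the three segments have $|u|\leq K+1$, so \eqref{eqUniform} gives
\begin{equation}
\bar W\leq-\tfrac14\delta^{-1/3}+C\log(\delta^{-1}+2K+2).
\end{equation}
For small $\delta$ this is less than $-R$.
\end{proof}

\paragraph{IV. Discretization of the limit.}
For $k_0\in\{0,1\}$ and $k_1\in\{M-1,M\}$, define
\begin{equation}\label{eqHM}
H_M({\bf u})=\sum_{k_0\leq k<k_1}\big(\cL(u_k,t_k;u_{k+1},t_{k+1})+\delta V(t_k)u_k^2\big)-\kappa u_{k_0}^2.
\end{equation}

\begin{lem}\label{lemMesh}
Almost surely the following statements hold as $M\to\infty$, for each choice of $k_0,k_1$.
\begin{itemize}
\item[(a)] For every $\gamma$, the choice $u_k=\gamma(t_k)$ gives $\liminf H_M({\bf u})\geq H(\gamma)$.
\item[(b)] Let ${\bf u}={\bf u}^{(M)}$ be uniformly bounded, with $u_{k_1}\to0$, and with $u_{k_0}\to0$ if $\kappa=\infty$. Then $\limsup H_M({\bf u})\leq\chi$.
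\end{itemize}
\end{lem}
\begin{proof}
The landscape is continuous and superadditive under concatenation. By~\cite[Corollary~10.7]{DOV22}, on bounded sets
\begin{equation}\label{eqDOV}
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\leq C(t-s)^{1/4},
\end{equation}
with a finite random $C$.

In (a), the sum of the $\cL$-terms over all $0\leq k<M$ is at least $|\gamma|_\cL$. The omitted terms are at most $C\delta^{1/4}$, and the other terms of \eqref{eqHM} converge.

In (b), pass to a subsequence which realizes the upper limit. We may assume that $H_M({\bf u})$ is bounded from below along it. Superadditivity and \eqref{eqDOV} then give $(u_j-u_i)^2\leq C(t_j-t_i)$ for all $i<j$. So along a further subsequence the interpolated paths converge uniformly to some $\gamma$ with the required boundary values. Given a partition of $[0,\tau]$, bound the sum of the $\cL$-terms by the sum over the nearest mesh times, and use continuity. Taking the infimum over partitions gives $\limsup H_M({\bf u})\leq H(\gamma)$.
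\end{proof}

Let $H_M^N$ be defined as in \eqref{eqHM}, with $\cL$ replaced by $\bar G$ across slab $k$. Distinct slabs are independent, as are the increments of $\cL$. So by Proposition~\ref{propSheet}, $H_M^N$ converges in law to $H_M$, uniformly on compact sets.

\paragraph{V. The limit for one characteristic.}
Let $W^*$ be the maximum of $W$ over the admissible paths in $\cC_\e$. We write $o_\delta(1)$ for a quantity which tends to zero as $N\to\infty$ and then $\delta\to0$, with $K$ fixed.

\emph{Lower bound.} Take $k_1=M$ and let the last slab end at $P$. For a corner start, take $k_0=0$ and start from an initial point within $\Or(1)$ of the corner. For a smooth start, take $k_0=1$. Let $Z^-$ be the maximum of $H_M^N$ over the free variables $|u_k|\leq K$, and concatenate the corresponding $\omega^0$-geodesics.

For a smooth start we complete this path by the $\omega^0$-geodesic from the initial point whose $u$-coordinate is closest to $u_1$. The choice of $u_1$ is independent of slab $0$. So by Corollary~\ref{corOnePoint}, the new segment has $\bar G\geq-\delta^{1/4}$ with probability $1-o_\delta(1)$.

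Fix $s$. On $\{Z^->s\}$, outside an event of probability $o_\delta(1)$, the resulting admissible path has $\bar W\geq s-CK^2-1$. Lemma~\ref{lemOsc}, Lemma~\ref{lemPotential} and \eqref{eqBoundary} then give $W^*\geq Z^--o_\delta(1)$. Let $N\to\infty$, then $\delta\to0$, then $K\to\infty$, and use Lemma~\ref{lemMesh}(a). Since $W^*$ increases with $\e$, we obtain for every fixed small $\e$
\begin{equation}\label{eqLower}
\liminf_{N\to\infty}\Pb(W^*>s-a)\geq\Pb(\chi>s)\qquad(s\in\R,\ a>0).
\end{equation}
By Proposition~\ref{propLocalization}, this implies that $\chi<\infty$ almost surely. Also $\chi>-\infty$, as one sees by taking a landscape geodesic in \eqref{eqChi}.

\emph{Upper bound.} Now take $k_0=1$ and $k_1=M-1$. Let $Z$ be the maximum of $H_M^N$ under the constraints $|u_k|\leq K$ and $|u_{M-1}|\leq2\delta^{1/3}$, together with $|u_1|\leq2\delta^{1/3}$ for a corner start. In the definition of $Z$ we allow only paths inside $\cC_\e$. This restriction can only decrease it. So by Lemma~\ref{lemMesh}(b),
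\begin{equation}\label{eqUpper1}
\Pb(Z\geq s+a)\leq\Pb(\chi\geq s)+o_\delta(1).
\end{equation}

Given $a>0$, use \eqref{eqLower} to choose $R$ with $\Pb(W^*<-R)\leq a$ for large $N$. Let $K$ be at least the constant of Proposition~\ref{propLocalization}, and let $\e\leq\e_1$. Outside an event of probability $2a+o_\delta(1)$, the path attaining $W^*$ has $\|\pi\|\leq K$ and $\bar W\geq-R-CK^2-1$. By Lemma~\ref{lemOsc} it has $\osc(\pi)\leq\delta^{1/3}$, so it satisfies the constraints defining $Z$. By \eqref{eqUniform}, its first and last slabs contribute at most $C\delta^{1/3}\log(\delta^{-1}+2K)$. Lemma~\ref{lemPotential} and \eqref{eqBoundary} now give
\begin{equation}\label{eqUpper2}
\Pb(W^*>Z+a)\leq2a+o_\delta(1).
\end{equation}

Take the limits $N\to\infty$, $\delta\to0$, $K\to\infty$ in this order, with $\e$ small in terms of $\delta$ and $K$. By \eqref{eqLower}--\eqref{eqUpper2}, both $W^*$ and $Z$ converge in law to $\chi$. Hence the mean of $\arctan Z-\arctan W^*$ tends to zero, and by \eqref{eqUpper2} so does the mean of its negative part. Therefore
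\begin{equation}\label{eqClose}
Z-W^*\to0\quad\textrm{in probability}.
\end{equation}
This plays the role that slow decorrelation has in~\cite{FN15,FN20}.

\paragraph{VI. Asymptotic independence.}
Two distinct maximizers of \eqref{eqVar} can meet only at their ends. Indeed, switching from one to the other at a common interior point produces a maximizer, which is smooth by hypothesis. The two tangents thus agree, hence so do the values of $A$ and $B$, and the curves coincide by uniqueness for \eqref{eqChar}.

Let $W^*_k$, $Z_k$, $\Psi_k$ refer to the $k$th characteristic. The variable $Z_k$ depends only on the $E_p$ in its cylinder, without the first and last slabs. For $\e$ small in terms of $M$ these sets are disjoint, so $Z_1,\ldots,Z_\ell$ are independent. By Lemma~\ref{lemMacro} and \eqref{eqLower}, with probability tending to one,
\begin{equation}
G=\max_{k\leq\ell}\big(\Psi_k(P)+N^{1/3}W_k^*\big),\qquad \Psi_k(P)=N\cT+N^{1/3}\Big(\frac\alpha{A^{(k)}}+\frac\beta{B^{(k)}}\Big)+\Or(1).
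\end{equation}
By \eqref{eqClose} we may replace $W_k^*$ by $Z_k$. Thus $N^{-1/3}(G-N\cT)$ converges in law to $\max_k(\chi_k+\alpha/A^{(k)}+\beta/B^{(k)})$, where the $\chi_k$ are independent with laws $F_{\tau_k,V_k,\kappa_k}$. In view of \eqref{eqLPP}, this is \eqref{eqMain}.\qed

\section{Proof of Theorem~\ref{ThmNotTW}}\label{SectNotTW}
We write $\chi_V$ and $H_V$ to display the potential. The idea is that paths realizing a very large value stay close to zero and do not feel $V$. The upper tail therefore fixes both the scale and the centering.

\paragraph{I. Paths with a large value.}
Put $\Gamma_s(t)=\sup\{|\gamma(t)|:H_V(\gamma)>s\}$, with $\sup\emptyset=0$. We claim that for some $c_1>0$, and all $s\in\R$, $x>0$ and $t\in(0,\tau)$,
\begin{equation}\label{eqShear}
\Pb(\Gamma_s(t)>x)\leq2\,\Pb(\chi_V\geq s+c_1x^2).
\end{equation}

Use \eqref{eqHM} with $k_0=0$ and $k_1=M$, on vectors with the same boundary conditions as $\gamma$. Let
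\begin{equation}
Q_M({\bf u})=\sum_k\frac{(u_{k+1}-u_k)^2}\delta-\delta\sum_kV(t_k)u_k^2.
\end{equation}
By \eqref{eqQ}, $Q_M({\bf u})\geq c_1\max_ku_k^2$ for large $M$. The fields $\cL(x,t_k;y,t_{k+1})+(x-y)^2/\delta$ are independent and stationary in $(x,y)$~\cite[Lemma~10.2]{DOV22}. So for any deterministic ${\bf g}$, as processes in ${\bf u}$,
\begin{equation}
H_M({\bf u}+{\bf g})\stackrel{(d)}{=}H_M({\bf u})-2Q_M({\bf u},{\bf g})-Q_M({\bf g}).
\end{equation}

Let $t_k$ be the mesh time nearest to $t$, and let ${\bf g}$ minimize $Q_M$ subject to $g_k=x$. Then $Q_M({\bf u},{\bf g})=u_kQ_M({\bf g})/x$, and $\max_i|g_i|\leq K'$ uniformly in $M$. Hence the maximum of $H_M$ over $\{u_k\geq x,\ \max_i|u_i|\leq K\}$ is stochastically dominated by its maximum over $\{\max_i|u_i|\leq K+K'\}$, minus $c_1x^2$. Let $M\to\infty$ and then $K\to\infty$. By Lemma~\ref{lemMesh}, $\sup\{H_V(\gamma):\gamma(t)>x\}$ is stochastically dominated by $\chi_V-c_1x^2$. The same holds for $\gamma(t)<-x$, which proves \eqref{eqShear}.

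\paragraph{II. Comparison of the tails.}
For another potential $\tilde V$, on the event $\{\chi_V>s\}$ we have $\chi_{\tilde V}\geq s-\|V-\tilde V\|_\infty\int_0^\tau\Gamma_s^2$. So \eqref{eqShear} and Markov's inequality give, for every $a>0$,
\begin{equation}\label{eqTails}
\Pb(\chi_{\tilde V}\geq s-a)\geq\Pb(\chi_V>s)-\frac Ca\int_0^\infty\Pb(\chi_V\geq s+y)\,dy.
\end{equation}

Suppose that $\chi_V$ has the law of $\sigma\chi_0+\mu$. Both laws in \eqref{eqTW} have upper tails asymptotic to $Cs^{-\nu}\exp(-\frac43\tau^{-1/2}s^{3/2})$, for suitable $C$ and $\nu$~\cite{TW94,TW96}. The integral in \eqref{eqTails} is therefore $o(\Pb(\chi_V>s))$ as $s\to\infty$, and the same is true for the zero potential. Applying \eqref{eqTails} to the pairs $(V,0)$ and $(0,V)$ gives
\begin{equation}\label{eqSandwich}
(1-o(1))\,\Pb(\chi_0>s+a)\leq\Pb(\chi_V>s)\leq(1+o(1))\,\Pb(\chi_0>s-a).
\end{equation}
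This forces $\sigma=1$ and $|\mu|\leq a$ for every $a>0$. So $\chi_V$ and $\chi_0$ have the same law. They are ordered because $V$ has constant sign, and hence $\chi_V=\chi_0$ almost surely.

\paragraph{III. The contradiction.}
The identity $\chi_V=\chi_0$ provides paths $\gamma_l$ with $|\gamma_l|_\cL\to\chi_0$ and $\int|V|\gamma_l^2\to0$. Namely, take almost maximizers of $H_0$ if $V\geq0$, and of $H_V$ if $V\leq0$. Along a subsequence, $\gamma_l(t)\to0$ for almost every $t$ with $V(t)\neq0$. Let $\chi_0^{(t)}$ be the variable $\chi_0$ for the interval $[0,t]$. By continuity and Fubini's theorem there is a deterministic $t\in(0,\tau)$ such that
\begin{equation}
\chi_0\leq\chi_0^{(t)}+\cL(0,t;0,\tau)\quad\textrm{almost surely}.
\end{equation}
Let $e=\tau^{-1/3}\E\chi_0$. Both Tracy-Widom laws have negative mean, so $e<0$. Also $\E\cL(0,0;0,1)\leq e$. Taking expectations gives $\tau^{1/3}e\leq(t^{1/3}+(\tau-t)^{1/3})e$. This is false, since $t^{1/3}+(\tau-t)^{1/3}>\tau^{1/3}$.\qed

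\begin{remark}
The limit in Corollary~\ref{CorBottleneck} is not of GOE type either. If it were, the proof of \eqref{eqSandwich} would still apply and would identify its law as $F_{1,0,0}$. But that law has a larger mean than $F_{1,0,\infty}$, while $V\leq0$ can only lower the mean.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{propLines}}\label{AppLines}
The array $\Lambda$ is the exponential limit of a Schur process~\cite{OR03}. We use two of its properties, see~\cite{BP08,DW09}.

First, it interlaces: $\Lambda_{k+1}(m+1)\leq\Lambda_k(m)\leq\Lambda_k(m+1)$. Given all other variables, $(\Lambda_k(m))_{m_1<m<m_2}$ is a bridge of the random walk whose $m$th step is exponential with rate $A_m$, conditioned on interlacing with the neighboring lines.

Second, the points $(m,\Lambda_k(m))$ with $\Lambda_k(m)>0$ form a determinantal process with kernel
\begin{equation}\label{eqKernel}
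{\sf K}(m,x;m',x')=-{\bf 1}_{m<m'}\,g_{m,m'}(x'-x)+\frac1{(2\pi i)^2}\oint dz\oint dw\,\frac{e^{f_m(z)-xz-f_{m'}(w)+x'w}}{w-z}.
\end{equation}
Here $e^{f_m(z)}=\prod_{i\leq m}(1+z/A_i)\big/\prod_{j\leq n}(1-z/B_j)$, and $g_{m,m'}$ is the density of the sum of the steps $m+1,\ldots,m'$. The contours are disjoint and positively oriented, with $z$ surrounding the $B_j$ and $w$ surrounding the $-A_i$.

\subsubsection*{Finite-dimensional distributions and the upper tail}
Let $y_m$ be bounded, so that $m$ and $\sigma^3$ are of order $n$. Put $h(z)=f_m(z)-\mu_mz$. Then
\begin{equation}\label{eqHprime}
h'(z)=-\Phi_mz+z^2\Big(\sum_i\frac1{A_i^2(A_i+z)}+\sum_j\frac1{B_j^2(B_j-z)}\Big).
\end{equation}
On a ray $z=re^{i\varphi}$ with $\cos2\varphi=0$, this gives
\begin{equation}
\frac d{dr}\operatorname{Re}h(z)=r^2\cos(3\varphi)\Big(\sum_i\frac1{A_i|A_i+z|^2}+\sum_j\frac1{B_j|B_j-z|^2}\Big).
\end{equation}
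Hence $\operatorname{Re}h\leq-C^{-1}n\min\{r^3,r\}$ for $\varphi=\pm\pi/4$, and $\operatorname{Re}h\geq C^{-1}n\min\{r^3,r\}$ for $\varphi=\pm3\pi/4$.

Since $x,x'>0$, we may open the $z$-contour to the first pair of rays shifted by $1/\sigma$, and the $w$-contour to the second pair shifted by $-1/\sigma$. By \eqref{eqHprime}, the shift changes $h$ by at most $C(1+\sigma r+\sigma^2\min\{r^2,r\})$. This is absorbed by the previous bounds, up to an additive constant.

Now put $x=\mu_m+\sigma\xi$, $x'=\mu_{m'}+\sigma\xi'$, $z=\zeta/\sigma$ and $w=\zeta'/\sigma$, and let $y_m\to y$, $y_{m'}\to y'$. Then $h(z)\to\zeta^3/3-y\zeta^2$. By dominated convergence and the local central limit theorem, $\sigma{\sf K}$ converges, locally uniformly in $\xi,\xi'$, to
\begin{equation}
-{\bf 1}_{y<y'}\frac{e^{-(\xi'-\xi)^2/(4(y'-y))}}{\sqrt{4\pi(y'-y)}}+\frac1{(2\pi i)^2}\int d\zeta\int d\zeta'\,\frac{e^{\zeta^3/3-y\zeta^2-\xi\zeta}}{e^{\zeta'^3/3-y'\zeta'^2-\xi'\zeta'}}\,\frac1{\zeta-\zeta'},
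\end{equation}
with both contours oriented upwards. This is the extended Airy kernel~\cite{PS02,Jo03} in the coordinates of the parabolic Airy line ensemble.

On the contours $\operatorname{Re}(\zeta-\zeta')\geq2$, so $\sigma{\sf K}(m,x;m,x)\leq Ce^{-2\xi}$ for all $\xi\geq0$. Integrating gives the tail bound. This bound and the convergence of the point processes together give convergence of the finite-dimensional distributions of the lines.

\subsubsection*{Uniform convergence}
The density of a conditioned bridge is the exponential of a linear function, on a set closed under coordinatewise maxima and minima. By Holley's inequality~\cite{Pr74}, the bridge decreases stochastically when its endpoints, its floor or its ceiling are lowered. Moreover, by the local central limit theorem, rescaled free bridges converge to Brownian bridges of variance $2$. This convergence is uniform for bounded increments and for lengths in a compact subset of $(0,\infty)$.

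Fix $k$, a compact interval and a mesh $\eta\Z$. Let $E$ be the event that, at the mesh points of a slightly larger interval, the first $k$ lines are at least $20a$ apart, and each of them changes by at most $a$ over up to three mesh steps. The limiting lines are continuous and strictly ordered~\cite{CH14}. So $\Pb(E)\to1$ as $n\to\infty$, $\eta\to0$, $a\to0$ in this order. It remains to show that, in the same limit, each line stays within $8a$ of its value at the preceding mesh point.

\emph{No line falls by more than $2a$.} We use induction from the top line. Condition on everything except line $l$ inside one mesh interval, and let $v$ be its value at the left end. On $E$, and if the claim holds for line $l-1$, we may remove the floor and lower the ceiling to $v+10a$. The free bridge stays within $a$ of its chord, hence in $[v-2a,v+2a]$, except with probability $Ce^{-a^2/(C\eta)}+o(1)$. This bound survives the conditioning on the ceiling. Its sum over the $\Or(1/\eta)$ intervals tends to zero.

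\emph{No line rises by $8a$.} Let $y^*$ be the first point where line $l$ does so. Let $q_0\leq y^*<q_1<q_2<q_3$ be consecutive mesh points, and let $v$ be the value of the line at $q_0$. Condition on $y^*$ and on everything except line $l$ in $(y^*,q_3)$. Suppose that line $l$ is at least $v-a$ at $q_3$, and that line $l-1$ is above $v+11a$ on $[q_0,q_3]$. These conditions are measurable with respect to the conditioning, and they hold on $E$ together with the previous claim.

Lower the endpoints to $v+8a$ and $v-a$, remove the floor, and lower the ceiling to $v+10a$. The chord is at least $v+5a$ at $q_1$. So with conditional probability at least $1/2$, line $l$ exceeds $v+4a$ at $q_1$, which violates $E$. The probability that such a rise occurs, together with $E$ and the previous claim, is therefore at most $2\,\Pb(E^c)$. This proves tightness and completes the proof.\qed

\end{document}
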